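# Classification of semisimple symmetric tensor categories in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify symmetric fusion categories, and more generally finitely generated semisimple symmetric tensor categories of moderate growth, in characteristic $p>557$ and $5\le p\le 13$. This proves Ostrik's classification conjecture for these primes. The conjecture is known to fail for $p=29$; we show that over all primes only finitely many additional building blocks occur. We deduce the growth conjectures of Coulembier, Etingof and Ostrik for every $p$, and answer two questions of Czenky.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p\ge5$, and put $\ell=(p-1)/2$. The Verlinde category $\mathrm{Ver}_p=\mathrm{Ver}_p^+\boxtimes\mathrm{sVec}$ has simple objects $L_1=\mathbf 1,\dots,L_{p-1}=\Pi$. The Lie algebra $\mathfrak s=\mathfrak{sl}(L_2)\cong L_3$ acts canonically on each of its objects.

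Call a Lie algebra $\mathfrak g$ in $\mathrm{Ver}_p^+$ an **SLR algebra** if it is simple, is linearly reductive (its modules are semisimple), and has a homomorphism $\mathfrak s\to\mathfrak g$ inducing the canonical action. Its modules in $\mathrm{Ver}_p^+$ on which $\mathfrak s$ acts canonically form a symmetric fusion category $\mathcal C(\mathfrak g)$. Write
$$\mathfrak g=\bigoplus_{i=1}^rL_{2m_i+1}=\bigoplus_m E_m\otimes L_{2m+1},\qquad 1=m_1\le\dots\le m_r\le \ell-1 .$$
We call the $m_i$ the *exponents*.

Let $\mathbf G$ be an adjoint simple group with Coxeter number less than $p$. Restricting its Lie algebra to a principal $SL_2$ and semisimplifying gives zero or an SLR algebra. We call these SLR algebras **standard**. For them $\mathcal C(\mathfrak g)$ is the Gelfand–Kazhdan and Georgiev–Mathieu category $\mathrm{Ver}_p(\mathbf G)$ [CEN].

### Previous results

Every semisimple symmetric tensor category of moderate growth fibres over $\mathrm{Ver}_p$ [O, CEO1]. Ostrik conjectured that the finitely generated ones are obtained from the categories $\mathrm{Ver}_p(\mathbf G)$ by products, equivariantization and change of symmetry [CEO2, Conjecture 4.1]. The following was known.

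- The conjecture holds for $p=2,3$ [CEO1]. A proof for $p=5$ is announced in [CEO2].
- Coulembier, Etingof and Newton [CEN] classified the subalgebras of $\mathfrak{sl}(L_n)$.
- Newton [N] classified the simple algebras of length at most three with canonical $\mathfrak s$-action, and such subalgebras of standard algebras. He found a nonstandard SLR algebra $L_3\oplus L_{15}\oplus L_{27}$ for $p=29$, so the conjecture is false for that prime.
- Etingof and Hu [EH] computed the Chevalley–Eilenberg cohomology of linearly reductive Lie algebras in $\mathrm{Ver}_p^+$.
- Czenky [Cz] proved that a non-super-Tannakian symmetric fusion category has rank at least $(p-1)/2$.

To my knowledge, for no $p\ge7$ was the length of an SLR algebra known to be bounded.

### New results

**Theorem A.**

1. *Let $\mathcal C$ be a finitely generated semisimple symmetric tensor category of moderate growth. There are SLR algebras $\mathfrak g_1,\dots,\mathfrak g_n$ and an ordinary linearly reductive group scheme $\Gamma$ acting on $\bigoplus\mathfrak g_i$ such that*
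$$\mathcal C\simeq\big(\mathcal C(\mathfrak g_1)\boxtimes\dots\boxtimes\mathcal C(\mathfrak g_n)\big)^\Gamma .$$
*The symmetry is twisted by a central element of $\Gamma$ of order at most $2$ that acts trivially on the $\mathfrak g_i$.*
2. *If $p>557$ or $p\le13$, every SLR algebra is standard. Thus Ostrik's conjecture holds for these primes.*
3. *For each remaining prime there are only finitely many SLR algebras. A nonstandard one contains neither $L_5$ nor $L_7$, and its tensor square is a sum of five simple modules.*

By Nagata's theorem, $\Gamma$ is an extension of a finite group of order prime to $p$ by a connected diagonalizable group scheme. I do not determine the nonstandard algebras for $17\le p\le557$, and I do not expect the bound $557$ to be sharp.

Theorem A proves [CEO2, Conjecture 1.4], which bounds the size of simple linearly reductive group schemes for fixed $p$. As shown there, this implies their Conjectures 1.3 and 1.2. The latter is the following statement, previously known in general with $\delta^2$ in the exponent.

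**Corollary B.** *Let $V$ be an object of a symmetric tensor category of moderate growth, for example a modular representation of a group. Let $d_n$ count the indecomposable summands of $V^{\otimes n}$ of nonzero dimension, and suppose $\delta=\lim d_n^{1/n}\neq0$. Then $\liminf d_n/\delta^n\ge e^{-A_p\delta}$, where $A_p$ depends only on $p$.*

The next theorem holds for all $p\geq 5$ and includes the nonstandard algebras.

**Theorem C.** *Let $\mathfrak g$ be an SLR algebra.*

1. *The ring $(S\mathfrak g^*)^{\mathfrak g}$ is a complete intersection with generators of degrees $m_i+1$ and relations of degrees $p-m_i$. Moreover,*
$$\operatorname{rank}\mathcal C(\mathfrak g)=\prod_i\frac{p-m_i}{m_i+1}.$$
2. *$\mathcal C(\mathfrak g)$ lifts to a ribbon fusion category in characteristic zero.*

The following corollary answers both questions in the introduction of [Cz].

**Corollary D.** *The only non-super-Tannakian symmetric fusion category of rank less than $(p+3)/2$ is $\mathrm{Ver}_p^+$.*

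The proof has three main steps. An analogue of Kostant's theory of invariants gives a parity rule for the bracket (§3). This rule lets us solve the Jacobi identity when $2$ or $3$ is an exponent (§4). The other algebras satisfy the relations of Deligne's exceptional series, and we bound them by lifting to characteristic zero and taking the Galois trace of a quantum dimension (§§5–6).

## 2. Preliminaries and proof of Theorem A(1)

Formulas involving elements of objects of $\mathrm{Ver}_p$ refer to points over commutative algebras.

Let $V_m$ be the $SL_2$-module of binary forms of degree $2m$, said to have *spin* $m$. Its image is $L_{2m+1}$. The space $\mathrm{Hom}(L_{2a+1}\otimes L_{2b+1},L_{2c+1})$ is spanned by the transvectant of order $a+b-c$ if the triangle inequalities hold and $a+b+c\le p-2$. Otherwise it is zero. We also use the following facts.

**(F1)** Suppose four simple $SL_2$-modules have highest weights at most $p-2$, with sum at most $2(p-2)$. Then semisimplification is injective on the invariants of their tensor product. This follows from the fusion rules.

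**(F2)** [EOV, Et] For $2\le n\le p-2$, the top nonzero powers of $L_n$ are $\Lambda^nL_n=\mathbf 1$ and $S^{p-n}L_n=\Pi^{n-1}$. The Koszul and de Rham complexes of $L_n$ have homology $\mathbf 1\oplus(S^{p-n}L_n\otimes\Lambda^nL_n)$. The same holds for $n=1$ if $k[x]$ is replaced by $k[x]/(x^p)$.

**(F3)** [V] Affine group schemes $G$ of finite type in $\mathrm{Ver}_p$ are equivalent to Harish-Chandra pairs $(G_0,\mathrm{Lie}\,G)$. One has $\mathcal O(G)\cong\mathcal O(G_0)\otimes S((\mathrm{Lie}\,G/\mathrm{Lie}\,G_0)^*)$.

**(F4)** [CEO2, §3.5; EOV, §8] If $G$ is linearly reductive, so are its Frobenius kernel and the subgroups of that kernel. By Masuoka's theorem, $\mathrm{Lie}\,G$ then contains no copy of $\Pi$.

**(F5)** [EH] A linearly reductive Lie algebra $\mathfrak g$ in $\mathrm{Ver}_p^+$ contains no $\mathbf 1$ and is a sum of simple ideals. Its subalgebras are linearly reductive. The algebra $H=(\Lambda\mathfrak g^*)^{\mathfrak g}$ is exterior on generators of degrees $2m_i+1$, and $H^\bullet_{CE}(\mathfrak g,V)=H\otimes V^{\mathfrak g}$.

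*Proof of Theorem A(1).* By [CEO1], $\mathcal C=\mathrm{Rep}(G,\phi)$, where $G$ is linearly reductive of finite type and $\phi:\pi_1(\mathrm{Ver}_p)\to G$. By (F4), $\mathrm{Lie}\,G$ is a direct sum of minimal ideals. An abelian one is central, so $\mathfrak s$ kills it and it equals $\mathbf 1$.

Let $\mathfrak g=\bigoplus L_{n_i}$ be a nonabelian minimal ideal. Let $K$ be the image of the Frobenius kernel of $G$ in $GL(\mathfrak g)$. An ideal complementary to $\mathfrak g$ in $\mathrm{Lie}\,K$ acts by zero on $\mathfrak g$, so $\mathrm{Lie}\,K=\mathfrak g$. We show that all $n_i$ are odd and greater than $1$.

We first follow the method of [EH]. By Cartan's formula and linear reductivity, the de Rham cohomology of $K$ is $H=(\Lambda\mathfrak g^*)^{\mathfrak g}$, and $H_{CE}(\mathfrak g,V)=H\otimes V^{\mathfrak g}$ for $K$-modules $V$. Filter the de Rham complex by powers of its augmentation ideal. By (F2), the first page is generated by classes of degree $n_i$, weight $p$ and parity $n_i-1$. These classes span the primitive elements. The differentials preserve primitives and raise weight, so they vanish.

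Since $H^1=0$, no $n_i$ equals $1$. If $n$ is the least even $n_i$, the first class of odd parity in $H$ has degree $n$.

Put $R=(S\mathfrak g^*)^{\mathfrak g}$ and consider the invariant Weil algebra $\mathcal W=(S\mathfrak g^*\otimes\Lambda\mathfrak g^*)^{\mathfrak g}$, with symmetric generators in degree $2$. The Weil algebra is isomorphic to the Koszul complex. By (F2), its cohomology is generated in degrees $2p-n_i\ge p+2$. Filtering by symmetric degree gives
$$R\otimes H\ \Longrightarrow\ H^\bullet(\mathcal W).\tag{2.1}$$

Suppose $n$ exists. A lowest class of odd parity in $R$ cannot have degree at most $n$, because nothing could hit it. The odd class in $H^n$ then has no possible target, so it survives. This is a contradiction.

Thus each nonabelian minimal ideal is SLR, and their sum $\mathfrak g'$ is the sum of the nontrivial isotypic components of $\mathrm{Lie}\,G$. By (F3), $G=\Gamma\ltimes\exp\mathfrak g'$ with $\Gamma=G_0$. The map $\phi$ consists of $\mathfrak s\to\mathfrak g'$ and an element of $\Gamma$ acting on $\mathcal O(G)$ by parity, hence trivially. This is the asserted description. ∎

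## 3. Invariants and the parity rule

From now on $\mathfrak g$ is an SLR algebra and $\mathcal U=U(\mathfrak g)$. As an object of $\mathcal C(\mathfrak g)$,
$$S\mathfrak g\cong\mathcal U\cong\bigoplus_{X\text{ simple}}X\otimes X^*.\tag{3.1}$$

*Proof of Theorem C(1).* We apply Borel's transgression argument to (2.1), using cohomological degrees. Let $n\le p-2$ be odd. Suppose the generators of $H$ of degree less than $n$ have lifts $x_i\in\mathcal W$ with $dx_i=I_i\in R$. Let $P$ be the polynomial ring on these $I_i$, and let $A=R\otimes\Lambda(x_i)$. Then $H(A)=\mathrm{Tor}^P(R,k)$.

By (2.1), the cone of $A\to\mathcal W$ has no cohomology below degree $n$. Its first page vanishes in degree $n+1$, so its $H^n$ is the space of degree-$n$ generators of $H$. Hence $H^i(A)=0$ for $0<i\le n$, and $H^{n+1}(A)$ is that space.

The module $\mathrm{Tor}_1$ has odd total degrees, so it starts in degree at least $n+2$. Minimality of the resolution gives the same bound for higher Tor. Therefore $P\to R$ is injective through degree $n+1$ and surjective through degree $n$, and its cokernel in degree $n+1$ consists of the transgressions of the new generators.

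By induction all generators transgress. In particular,
$$k[I_1,\dots,I_r]\to R\ \text{ is bijective in polynomial degrees}\le\ell,\qquad \deg I_i=m_i+1.\tag{3.2}$$

At the last step $A\to\mathcal W$ is a quasi-isomorphism. So $\mathrm{Tor}^P(R,k)$ is exterior on $r$ generators of total degrees $2p-2m_i-1$. Choose them bihomogeneous. Their homological degrees are odd and sum to at most $r$, so all equal $1$. Thus $R$ is the asserted complete intersection. By (3.1), its dimension is the rank of $\mathcal C(\mathfrak g)$. ∎

We record three consequences.

- Simplicity gives $\dim R_2\le1$, so $\dim E_1=1$.
- Every subalgebra containing $\mathfrak s$ is SLR, because each of its simple ideals contains $L_3$.
- The Killing form is nondegenerate. Indeed, $\mathfrak g$ has a nondegenerate invariant form, and the Cartan tensor $\varphi$ spans $(\Lambda^3\mathfrak g)^{\mathfrak g}$. Semisimplicity forces $(\varphi,\varphi)\ne0$, and this is the trace of the Casimir operator up to a nonzero factor.

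We use the Killing form throughout. Put $Q(x)=(x,x)$ and $D=\dim\mathfrak g\in k$. Since $\mathfrak g$ is simple in a semisimple category, $D\neq0$.

Write $S^j=S^j\mathfrak s^*$, and view $x\in\mathfrak s$ as a binary quadratic form, so that $x^m\in L_{2m+1}$.

**Lemma 3.1.** *For $1\le m\le\ell-1$ and $0\le j\le\ell-1$, the following sequence is exact in $\mathrm{Ver}_p$:*
$$0\to S^{j-m}\xrightarrow{x^m}S^j\otimes L_{2m+1}\xrightarrow{\operatorname{ad}x}S^{j+1}\otimes L_{2m+1}.$$

*Proof.* Every nonzero $x\in\mathfrak{sl}_2$ has kernel $kx^m$ on $V_m$. On $\mathbb P(\mathfrak{sl}_2)$ we therefore have an exact sequence
$$0\to\mathcal O(-m)\to V_m\otimes\mathcal O\to V_m\otimes\mathcal O(1)\to\mathcal O(m+1)\to0 .$$
For $j\ge m-2$, twisting by $j$ and taking sections preserves exactness. All terms are tilting because $j+m+1<p$. The sequence therefore splits and remains exact in $\mathrm{Ver}_p$. For smaller $j$, multiply by a power of $Q$ to reach degree $m-2$ or $m-1$. This multiplication is injective. ∎

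**Proposition 3.2.**

1. *An equivariant homogeneous polynomial map on $\mathfrak g$ of degree at most $m_2$ is determined by its restriction to $\mathfrak s$.*
2. **(Parity rule.)** *The component $E_a\otimes E_b\to E_c$ of the bracket vanishes when $a+b+c$ is even.*

*Proof.* Write $\mathfrak g=\mathfrak s\oplus\mathfrak m$, with variables $x+v$. The *leading term* of an equivariant map is its component of lowest degree $n$ in $v$. If $n\ge1$, equivariance under $\mathfrak m$, read in degree $n-1$, says that $\operatorname{ad}x$ kills the leading term in each of its $n$ slots. By Lemma 3.1 its degree in $x$ is then at least $m_2$. This proves (1).

For invariants of degree $d\le\ell$, apply Lemma 3.1 to the slots successively. The leading term is a polynomial in $Q(x)$ and the functions $\eta_i=(x^{m_i},v_i)$, where $v_i$ is the component of $v$ in the $i$th summand. By (3.2), $\dim R_d$ is the number of monomials of degree $d$ in these functions. Hence every $\eta_i$ is a leading term.

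Thus, for every $y\in E_a$, some invariant $I$ has $\nabla I(x)=y\otimes x^a$ on $\mathfrak s$. Gradients of invariants commute, since $[u,\nabla I(x)]=d(\nabla I)_x[u,x]$ and $[\nabla J(x),x]=0$. Consequently
$$[y\otimes x^a,\ y'\otimes x^b]=0\qquad(y\in E_a,\ y'\in E_b).$$

Let $a+b-c=2n$ and $a+b+c\le p-2$. By Dixon's identity, the transvectant of $x^a$ and $x^b$ of order $2n$ is $Q(x)^nx^c$ times a unit times
$$\frac{(2n)!\,a!\,b!\,(a+b-n)!}{n!\,(a-n)!\,(b-n)!\,c!}\ne0 .$$
The map $Q^nx^c$ is nonzero in $\mathrm{Ver}_p$, because the Laplacian sends $Q^jx^c$ to $2j(2j+2c+1)Q^{j-1}x^c$, and these factors are nonzero for $1\le j\le n$. This proves (2). ∎

**Lemma 3.3.** *Suppose $\mathfrak h\supset\mathfrak s$ is a subalgebra, $\mathfrak g=\mathfrak h\perp\mathfrak m$, and $[\mathfrak m,\mathfrak m]\subset\mathfrak h$. Then $\mathfrak m$ is not an orthogonal sum of two nonzero $\mathfrak h$-modules. If $\mathfrak m=L_{2m+1}$ and $\mathfrak h=\mathfrak{so}(\mathfrak m)$, then $\mathfrak g\cong\mathfrak{so}(\mathfrak m\oplus\mathbf 1)$, which is standard of type $D_{m+1}$.*

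*Proof.* If $\mathfrak m=\mathfrak m_1\perp\mathfrak m_2$, invariance gives $[\mathfrak m_1,\mathfrak m_2]=0$. Then $\mathfrak m_1+[\mathfrak m_1,\mathfrak m_1]$ is a proper ideal. In the second situation, invariance determines the bracket on $\mathfrak m$ up to a nonzero scalar. ∎

## 4. The classical types

**Theorem 4.1.** *If $E_2\ne0$ or $E_3\ne0$, then $\mathfrak g$ is standard of classical type.*

### 4.1. The Jacobi identity in coordinates

Take $a=2$ if $E_2\neq0$, and $a=3$ otherwise. Choose $0\ne y\in E_a$, and let $\mathfrak h$ be the subalgebra generated by $\mathfrak s$ and $y\otimes L_{2a+1}$. It is simple. Let $1$ denote a basis vector of $E_1$.

Use the basis $v_j=X^{m+j}Y^{m-j}$ of $V_m$, with $ev_j=(m-j)v_{j+1}$, and put $M=m(m+1)$. By the parity rule, the action of $y\otimes L_{2a+1}$ is the image of an $SL_2$-equivariant map whose weight-zero component $T$ has the form
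$$a=2:\quad Tv_j=j\Big(Y_++\frac{m^2-j^2}{(2m-1)(2m+1)}Y_-\Big)v_j,$$
$$a=3:\quad Tv_j=j\Big(Y_++\frac{2(3M-1-5j^2)}{15(4M-3)}Y_0+\frac{(m^2-j^2)((m-1)^2-j^2)}{(2m+1)(2m-1)^2(2m-3)}Y_-\Big)v_j .$$
Here $Y_\pm:E_m\to E_{m\pm(a-1)}$ and $Y_0:E_m\to E_m$. The $Y_0$ term is absent for $m=1$ and $m=\ell-1$, where we set $Y_0=0$. The operator $Y_0$ is self-adjoint, and in each degree $Y_-$ is a nonzero multiple of the adjoint of $Y_+$.

The $\mathfrak h$-submodules of $\mathfrak g$ are the graded subspaces of $\bigoplus E_m$ stable under these operators. Their action on $\mathfrak h$ determines $\mathfrak h\cong\operatorname{ad}\mathfrak h$ up to isomorphism.

For $a=3$, choose $y$ so that $Y_0y=3\kappa y$ for a scalar $\kappa$. This is possible because the quadratic map $y\mapsto Y_0y$ has either a nontrivial zero or a fixed point on $\mathbb P(E_3)$.

Put $U=Y_-Y_+$ and $U'=Y_+Y_-$, and let $\nu$ be the value of $U$ on $E_1$. For $a=2$, the Jacobi identity gives on $E_m$
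$$(m-1)(m+3)U'-(m-2)(m+2)U=(2m+1)\nu.\tag{4.1}$$
For $a=3$ it gives
$$\nu=\frac{5(2m+5)(m-1)(m-2)}{4(2m+1)(2m-1)}U'-\frac{5(2m-3)(m+2)(m+3)}{4(2m+1)(2m+3)}U+\frac{M-2}{4M-3}Y_0^2,\tag{4.2}$$
$$\kappa Y_0=-\frac{5(2m+3)(m-2)(m-5)}{4(2m+1)(2m-1)}U'+\frac{5(2m-1)(m+3)(m+6)}{4(2m+1)(2m+3)}U-\frac{2M-9}{4M-3}Y_0^2,\tag{4.3}$$
$$(m-1)(m+6)Y_+Y_0-(m-3)(m+4)Y_0Y_+=6(2m+3)\kappa Y_+.\tag{4.4}$$
Equation (4.2) holds for all $m$, with its last two terms omitted at $m=\ell-1$. Equation (4.3) holds for $2\le m\le\ell-2$, and (4.4) holds for $m\le\ell-3$.

*Derivation.* Decompose $[T,[e,T]]$ according to $\Lambda^2V_2=V_1\oplus V_3$ or $\Lambda^2V_3=V_1\oplus V_3\oplus V_5$. By the Jacobi identity, its spin-$1$ part is a multiple of $e$. For $a=3$, its spin-$3$ part is a multiple of $[e,T]$. These statements hold in every block that is nonzero in $\mathrm{Ver}_p$, which gives the stated ranges. All decompositions involved are defined over $\mathbb Z_{(p)}$, so the coefficients can be computed over $\mathbb Q$.

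A path $m\to m'\to m''$ whose two steps have polynomial coefficients $f(j)$ and $g(j)$ contributes
$$2(m'-j)g(j+1)f(j)-(m-j)g(j+1)f(j+1)-(m''-j)g(j)f(j).$$
For $m''=m$, divide by $m-j$ and put $J=j(j+1)$. Omitting the normalizing factors that are independent of $j$, the contributions are:

- up then down, $a=2$: $\ (2m+6)J-m(m+2)$;
- up then down, $a=3$: $\ -(4m+15)J^2+\big(4(m+1)(m+2)(m+4)-2\big)J-m(m+1)(m+2)(m+3)$;
- $Y_0$ twice: $\ -9(5J-M+2)^2$;
- down then up: replace $m$ by $-1-m$ in the first two expressions.

Spins $1,3,5$ correspond to the polynomials
$$1,\qquad 5J-M+2,\qquad 21J^2-14(M-3)J+(M-2)(M-6).$$
Expanding in this basis gives (4.1)–(4.3). For $m''=m+2$, the weight-zero operators of spins $3$ and $5$ have coefficients $j$ and $j(3j^2-m^2-3m+1)$. Expanding in their commutators with $e$ gives (4.4). ∎

For $a=3$ the equations have the following solution, for any $z,t$:
$$\begin{gathered}\kappa=z-19t,\qquad \nu=(z-4t)(z-9t),\\ Y_0|_{E_m}=3z+(3-5M)t,\qquad U|_{E_m}=(z-(m+1)^2t)(z-(m+2)^2t).\end{gathered}\tag{4.5}$$

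The algebra $\mathfrak{sl}(L_n)=\mathfrak{sl}(L_{p-n})$, for $n\le\ell$, has exponents $1,\dots,n-1$. For $n\ge4$ it realizes (4.5) with $(z,t)=(n^2,1)$. Indeed, on the span of the simple root vectors of $\mathfrak{sl}_n$, the operator $T$ for $a=2$ is the three-term recurrence operator for Hahn polynomials, with $U|_{E_m}=n^2-(m+1)^2$. The operator for $a=3$ is its square minus a constant.

Under the operators for $a=3$, the odd and the even exponents of $\mathfrak{sl}(L_n)$ therefore form two simple modules. The odd part is the standard orthogonal or symplectic algebra of $L_n$, which we denote by $\mathfrak o_n$.

### 4.2. The case $a=2$

If $\nu=0$, then (4.1) gives $Y_-E_2=0$, so $y$ generates a proper ideal of $\mathfrak h$. Hence $\nu\ne0$. On $E_2$ the operator $U'=\nu$ factors through $E_1$, so $E_2=ky$.

Solving (4.1) on the vectors $Y_+^i1$ gives $U=\nu-\beta(m-1)(m+3)$ in degree $m$, for a constant $\beta$. These vectors therefore span $\mathfrak h$. If its top exponent is $n-1$, then $U$ vanishes there, so $U=\beta(n^2-(m+1)^2)$ with $\beta\ne0$. After rescaling $y$, the operators depend only on $n$. Thus $\mathfrak h\cong\mathfrak{sl}(L_n)$.

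Suppose a complement to $\mathfrak h$ has a lowest vector $v$, of degree $m_-\ge3$. On the vectors $Y_+^iv$, equation (4.1) gives
$$U=\nu\,\frac{m_-^2-(m+1)^2}{m_-^2-4}.$$
This is nonzero for all $m_-\le m\le\ell-1$, but it must vanish on the last nonzero vector. Hence $\mathfrak g=\mathfrak h$.

### 4.3. The case $a=3$

**Low degrees.** On $E_3$ the relations give
$$9U'=9\nu-Y_0(Y_0-3\kappa),\qquad Y_+(Y_0-3\kappa)=0 .$$
Let $K=\ker(Y_0-3\kappa)\subset E_3$. By adjointness, $Y_-E_5\subset K$. If $\nu=0$, then $Y_-K=0$, and $K\oplus E_5\oplus E_7\oplus\cdots$ meets $\mathfrak h$ in a proper nonzero ideal. Hence $\nu\ne0$.

It follows that $K=ky$ and $(y,y)\ne0$, and that $Y_+$ kills $y^\perp\subset E_3$. If $Y_+y\ne0$, it spans the image of $U'$ on $E_5$. By (4.2) and (4.3), $U'$ is a polynomial in $Y_0$ on $E_5$. So $Y_+y$ is an eigenvector of $Y_0$.

For $m\ge4$, equation (4.4) shows that $Y_+$ takes eigenvectors of $Y_0$ to eigenvectors or to zero. Equation (4.2) expresses $U$ in terms of $U'$ and $Y_0$. Thus $\mathfrak h$, and every simple submodule of $\mathfrak m=\mathfrak h^\perp$, is a *string*: it has one basis vector in each degree $m_-,m_-+2,\dots,m_+$. A string with $m_-=3$ has length one.

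**Long strings.** Suppose either that $m_-=1$ and $m_+\ge5$, or that $4\le m_-<m_+$. By (4.4), the eigenvalues of $Y_0$ in degrees $m\ge3$ are $3\kappa-5(M-12)t$ for some $t$. Put $z=\kappa+19t$.

Let $\delta$ be the difference between $\nu$ and its value in (4.5). Let $\delta_m$ be the corresponding difference for the eigenvalue of $U$, which we take to be zero in degrees $m_--2$ and $m_+$. Suppose $m\ge3$ and both $m$ and $m+2$ occur in the string. Eliminating variables from (4.2) and (4.3), first on $E_m$ and then on $E_{m+2}$, gives
$$25(m+3)(m^2+m-3)\,\delta_m=(2m+3)^2(m-5)\,\delta,$$
$$25m(m^2+5m+3)\,\delta_m=(2m+3)^2(m+8)\,\delta .$$
If $m+2=\ell-1$, the condition $Y_0=0$ there gives $z=t/4$. The truncated equation (4.2) then gives $175\delta_m=64\delta$, which is again the second equation.

The determinant of this system is $\pm150(m-1)(m+4)(2m+3)^3\ne0$. So $\delta=\delta_m=0$. Now (4.2) gives $\delta_{m_+}=0$; when $m_+=\ell-1$ this follows instead from $z=t/4$. If $m_-\ge4$, it also gives $\delta_{m_--2}=0$.

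Since $U$ is nonzero below the top of a simple string, we obtain
$$t\ne0,\qquad z/t\in\{(m_++1)^2,(m_++2)^2\}.$$
If $m_-\ge4$, then also $z/t\in\{(m_--1)^2,m_-^2\}$. This is impossible because $m_-+m_++2<p$. So all strings in $\mathfrak m$ have length one.

If $\mathfrak h$ has top exponent at least $5$, we conclude that $\mathfrak h\cong\mathfrak o_n$ for a unique $6\le n\le\ell$. The isomorphism is unique, since $t=1$ normalizes $y$. If the top exponent is $3$, then (4.2) gives $3\nu=28\kappa^2$. In that case $\mathfrak h\cong\mathfrak o_4\cong\mathfrak o_5$, and $\kappa\neq0$ normalizes $y$.

**Conclusion.** Every simple submodule of $\mathfrak m$ is an object $V=L_{2m+1}$ with $m\ge3$. The simple algebra $\mathfrak h$ embeds in $\mathfrak{gl}(V)$. Its image is generated by $L_3\oplus L_7$, so it is $\mathfrak{so}(V)$. By the uniqueness just proved, all these modules $V$ are isomorphic.

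The three simple summands of $V\otimes V$ contain $L_1$, $L_3$ and $L_5$ respectively, so none is $V$. Hence $[\mathfrak m,\mathfrak m]\subset\mathfrak h$. By Lemma 3.3, $\mathfrak g=\mathfrak h$ or $\mathfrak g\cong\mathfrak{so}(V\oplus\mathbf 1)$. This proves Theorem 4.1. ∎

## 5. Lifting to characteristic zero

We prove Theorem C(2) for $\mathcal C=\mathcal C(\mathfrak g)$. The lifting theorem of [ENO, §9] requires vanishing cohomology and does not apply. We use its deformation theory and show that there is one parameter and at most one relation. Let $\Omega\in(S^2\mathfrak g)^{\mathfrak g}$ be the Casimir tensor.

**Cohomology.** By (3.1), the Davydov–Yetter complex of $\mathcal C$ is the invariant part of the cobar complex of $\mathcal U$. Splicing copies of the Koszul complex in (F2) gives, additively,
$$\mathrm{Ext}_{S\mathfrak g^*}(\mathbf 1,\mathbf 1)=\Lambda\mathfrak g\otimes k[y_1,\dots,y_r],\qquad\deg y_i=2m_i+2 .$$
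The PBW filtration and (F5) now give
$$H^1(\mathcal C)=H^2(\mathcal C)=0,\qquad H^3(\mathcal C)=k\varphi,\qquad \dim H^4(\mathcal C)\le1 .$$
For the tensor functor $\otimes:\mathcal C\boxtimes\mathcal C\to\mathcal C$, the same argument gives $H^3(\otimes)=\Lambda^3(\mathfrak g\oplus\mathfrak g)^{\mathfrak g}$. In both cases a class in $H^3$ is detected by antisymmetrization.

**Obstructions.** Consider a braided deformation over an Artinian $W(k)$-algebra and a small extension of that algebra with kernel $k\epsilon$. We claim that the pentagon obstruction in $H^4(\mathcal C)$ is the only obstruction to lifting. The argument is modelled on Drinfeld's treatment of associators.

Suppose the associator has been lifted so that the pentagon holds. Lift the braiding $c$ arbitrarily, keeping it trivial on the unit. Let $\epsilon\beta$ be the defect in the Yang–Baxter equation.

The maps $1\otimes c\otimes1$ are a candidate monoidal structure on $\otimes$. Their defect is a $3$-cocycle $\eta$. Evaluate $\eta$ on triples of objects, each lying in one of the two factors of $\mathcal C\boxtimes\mathcal C$. It vanishes except on the patterns $(2,1,1)$ and $(2,2,1)$, where it gives the two hexagon defects.

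By naturality of $c$, antisymmetrizing either hexagon defect in its two like arguments gives $\pm\beta$. So both mixed components of $\operatorname{Alt}\eta$ are $\pm\beta$, and the unmixed components vanish. Therefore
$$\beta\in\big((\mathfrak g\otimes\Lambda^2\mathfrak g)\cap(\Lambda^2\mathfrak g\otimes\mathfrak g)\big)^{\mathfrak g}=k\varphi .$$

Adding $\epsilon\varphi$ to the associator changes $\beta$ by $\pm6\varphi$, so we can arrange $\beta=0$. Then $[\eta]=0$, and the monoidal structure on $\otimes$ lifts. Composing with autoequivalences of the two factors makes its restriction to each factor the identity. Such a structure is equivalent to a braiding [JS, §5]. This proves the claim.

**Tangent space.** For a first-order deformation, the Yang–Baxter equation forces the class of the associator to vanish. We may therefore assume that the associator is undeformed. The hexagons then say that the variation of $c$ lies in $(\mathfrak g\otimes\mathfrak g)^{\mathfrak g}=k\Omega$. So the tangent space is one-dimensional and is detected by $c^2$.

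By Schlessinger's theorem and the usual bound on relations (as in [M, Proposition 2]), the deformation functor has a hull $W(k)[[h]]/(f)$, where possibly $f=0$. Since $H^1(\mathcal C)=H^2(\mathcal C)=0$, each deformation has a unique balancing $\theta$ congruent to $1$. Uniqueness makes it a ribbon structure.

**The hull has a point in characteristic zero.** Twists in a ribbon fusion category are roots of unity by Vafa's theorem [BK, Theorem 3.1.19]. Its proof, by determinants in the lantern relation, works in every characteristic.

If $p\mid f$, we get a deformation over $k[[h]]$ with $c^2\ne1$. But $1+hk[[h]]$ has no torsion, so $\theta=1$ and hence $c^2=1$. This is a contradiction. Thus $p\nmid f$, and by Weierstrass preparation the hull is finite and free over $W(k)$. We obtain a ribbon lift over the ring of integers $\mathcal O$ of a finite extension of $W(k)[1/p]$. Its twists have $p$-power order. ∎

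## 6. The exceptional types

In this section $E_2=E_3=0$ and $\mathfrak g\ne\mathfrak s$.

First suppose $p\le13$. Any three exponents greater than $1$ have sum greater than $p-2$. So Lemma 3.3 applies with $\mathfrak h=\mathfrak s$, and $\mathfrak g=\mathfrak s\oplus L_{2m+1}$. For a symmetric pair, the Casimir of the subalgebra, taken with respect to the Killing form of $\mathfrak g$, acts on the simple complement by $1/2$. Here this says
$$m(m+1)=1+m(m+1)(2m+1)/6,\quad\text{that is,}\quad (m-1)(m-2)(2m+3)=0 .$$
Thus $\mathfrak g=L_3\oplus L_{p-2}$, which is standard by Lemma 3.3. From now on $p\ge17$.

### 6.1. The tensor square

The next lemma is a semisimple form of the relations of the exceptional series studied by Cvitanović, Deligne and Vogel.

**Lemma 6.1.** *We have $\Lambda^2\mathfrak g=\mathfrak g\oplus X$ and $S^2\mathfrak g=\mathbf 1\oplus Y\oplus Y'$, with five distinct simple summands. Moreover, $D\ne-2,3$, and $(\mathfrak g^{\otimes4})^{\mathfrak g}\cong[4]\oplus2[2,2]$ as an $S_4$-module.*

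*Proof.* Let $n_\lambda$ be the multiplicity of $[\lambda]$ in $(\mathfrak g^{\otimes4})^{\mathfrak g}$. Proposition 3.2(1) gives $\mathrm{Hom}(S^2\mathfrak g,\mathfrak g)=0$ and $\dim\mathrm{Hom}(S^3\mathfrak g,\mathfrak g)=1$. Together with (F5), this shows that the bracket spans $\mathrm{Hom}(\mathfrak g^{\otimes2},\mathfrak g)$, that $n_4=1$, and that $n_{31}=n_{1111}=0$.

The operator $\Omega$ is $-1$ on $\mathbf 1$, is $-1/2$ on $\mathfrak g\subset\Lambda^2\mathfrak g$, and is $0$ on the rest of $\Lambda^2\mathfrak g$. On $\mathfrak g^{\otimes 2}$ we have $\operatorname{tr}\Omega=0$ and $\operatorname{tr}\Omega^2=D$. So on $S_0=S^2\mathfrak g/\mathbf 1$,
$$\operatorname{tr}\Omega=(D+2)/2,\qquad\operatorname{tr}\Omega^2=3D/4-1 .$$
In particular $S_0\ne0$.

Let $P$ be a projector onto a simple summand $Y\subset S_0$, on which $\Omega=\omega$. View $P$ as a $4$-tensor. Since $n_{31}=0$, it has three conjugates $P_{12},P_{13},P_{14}$, indexed by the pairings of the legs. Their sum is $\tau q$, where $q$ is the sum of the three pairings by the Killing form. Contraction gives $\tau D(D+2)=2\dim Y\neq0$.

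The difference $P_{12}-P_{14}$ is antisymmetric in legs $1,3$. So $\Omega_{13}$ sends it to a multiple of $([x_1,x_3],[x_2,x_4])$. Also $P_{12}+P_{14}=\tau q-P_{13}$. These two facts determine $\Omega_{13}P$, and similarly $\Omega_{14}P$. Substituting in $\Omega_{12}+\Omega_{13}+\Omega_{14}=-1$ gives, on $S^2\mathfrak g$,
$$(2+3\omega)P=\tau(1+\omega+\Omega)q+b\,\Omega$$
for a scalar $b$. Evaluating on $\mathbf 1$ gives $b=\tau\omega(D+2)$. Hence on $S_0$,
$$(2+3\omega)P=\tau\big(2+2\omega+(2+(D+2)\omega)\Omega\big).\tag{6.1}$$
Multiplying by $\Omega$ and taking traces gives
$$(D+2)\,\omega(6\omega+1)=10.\tag{6.2}$$

So $\omega\ne0$. If $\omega=-2/3$, then $D=3$, and (6.1) forces $\Omega=1/2$ on all of $S_0$, a contradiction. Thus every such $P$ is a linear polynomial in $\Omega$. It follows that $S_0$ has at most two summands, and that they have distinct eigenvalues.

The modules $S^2\mathfrak g$ and $\Lambda^2\mathfrak g$ have no common summand, so $n_{211}=0$. Therefore
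$$\dim\mathrm{End}(\Lambda^2\mathfrak g)=n_{22}=\dim\mathrm{End}(S_0).$$
This number is not $1$, because $\Lambda^2\mathfrak g$ contains $L_3$ at least $r\geq2$ times. So it is $2$, and both roots of (6.2) occur. This excludes $D=3$. ∎

### 6.2. A bound on the exponents

Put $N=\sum_i(p-2m_i-1)$, the top degree of $S\mathfrak g$.

**Lemma 6.2.** *Let $\chi$ be a complex character of the Grothendieck ring of $\mathcal C(\mathfrak g)$. Then $\chi(\mathfrak g)\in\mathbb Z[\zeta_p]$, and its trace to $\mathbb Q$ is $N$.*

*Proof.* The Koszul homology of $\mathfrak g$ is a sum of copies of $\mathbf 1$. It is killed by $\mathfrak s$, and hence by $\mathfrak g$. So (F2) gives
$$\Big(\sum_n\chi(S^n\mathfrak g)t^n\Big)\Big(\sum_n\chi(\Lambda^n\mathfrak g)(-t)^n\Big)=(1-t^p)^r .$$
The first factor has degree $N$. At $t=1$ it equals $\sum_X|\chi(X)|^2>0$, by (3.1). It is therefore a product of $N$ factors $1-\zeta t$, with each $\zeta$ a primitive $p$th root of unity. Its linear coefficient has trace $N$. ∎

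**Proposition 6.3.** *We have $N<18p$. If $D=1$, then $\mathfrak g=L_3\oplus L_{p-2}$.*

*Proof.* We apply Lemma 6.2 to the quantum dimension $d$ of $\mathfrak g$ in the lift from §5. To compute $d$ we use the quantum Jacobi relation of Morrison, Snyder and Thurston [MST]. We include the calculation in order to exclude degenerate parameters.

Write $\theta_{\mathfrak g}=u^{-6}$, with $u$ of $p$-power order. The braiding $c$ acts on $\mathbf 1\subset\mathfrak g^{\otimes2}$ by $u^6$ and on $\mathfrak g$ by $-u^3$. In $\mathrm{End}(\mathfrak g^{\otimes2})$, let $\mathsf E$ be the cup-cap, $\mathsf I$ the projector onto $\mathfrak g$, $\rho$ the quarter rotation, and $\mathsf H=\rho\mathsf I$.

Eigenvalue multiplicities of operators of order prime to $p$ can be read modulo the maximal ideal of $\mathcal O$. By Lemma 6.1, $\rho^2=1$, and the $(-1)$-eigenspace of $\rho$ has basis $1-\mathsf E$, $\mathsf I-\mathsf H$.

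Since $\rho=\rho^{-1}$, the operator $\gamma=u^{-2}c\rho$ is, up to a scalar, a cyclic braiding of three legs. Its cube is a full twist and hence a scalar. Evaluation on $\mathsf E$ shows that $\gamma^3=1$. By Lemma 6.1 its fixed space has rank one, spanned by the average of $\mathsf E$. Averaging $\mathsf I$, and using $\rho c=c^{-1}$, we find $\alpha,x,y\in\mathcal O$ with
$$u^2\mathsf I+(c-u)\mathsf H=\alpha(u^2\mathsf E+c+u^{-2}),\qquad c-c^{-1}=x(1-\mathsf E)+y(\mathsf I-\mathsf H).\tag{6.3}$$

The operator $\mathsf H$ is $1$ on $\mathbf 1$. Let $\eta$ be its value on $\mathfrak g$. Evaluating (6.3) on these two summands gives
$$\begin{aligned}u^4-u^{-1}&=\alpha(d+u^4+u^{-4}),& 1-(u+u^{-1})\eta&=\alpha(u^{-4}-u),\\ u^6-u^{-6}&=x(1-d)-y,& u^{-3}-u^3&=x+y(1-\eta).\end{aligned}\tag{6.4}$$

If $u=1$, then $D\ne-2,3$ forces $\alpha=x=y=0$. In that case $\mathfrak g$ generates a symmetric fusion category in characteristic zero, so $\mathrm{FPdim}\,\mathfrak g$ is an integer by Deligne's theorem. This contradicts the linear independence over $\mathbb Q$ of the numbers $\mathrm{FPdim}\,L_{2m+1}$. Thus $u\ne1$.

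Eliminating $d$ and $\eta$ from (6.4), and cancelling the unit $u^2+u+1+u^{-1}+u^{-2}$, gives
$$\big((u^2-1+u^{-2})\alpha-u(u-1)\big)\big(x-y\alpha u^{-2}(u-1)\big)=0 .$$
If the first factor vanished, we would have $d=1+u^3+u^{-3}$ and hence $D=3$. So the second factor vanishes.

Let $s$ be the eigenvalue of $c$ on $Y$. It is a root of unity congruent to $1$. By (6.3) it is a root of
$$(\lambda^2-x\lambda-1)(\lambda-u)+y\alpha\lambda(\lambda+u^{-2})=(\lambda+1)\big(\lambda^2+(y\alpha-x-u-1)\lambda+u\big).$$
Put $t=u/s$. Then $(s-1)(t-1)=y\alpha-x$. The two equations on the left of (6.4) now give
$$(d+u+u^{-1})(s-1)(t-1)=-(u+u^{-1})\,u^{-5}(u^5-1)(u^6-1).\tag{6.5}$$

*The roots $s,t,u$ have order $p$.* Let $\xi$ generate the $p$-group $\langle s,t\rangle$, and write $s=\xi^a$, $t=\xi^b$. Map $\mathbb Z[\xi]$ to $\mathbb F_p[\epsilon]/(\epsilon^5)$ by $\xi\mapsto e^\epsilon$. The terms of order two in (6.5) give
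$$(D+2)ab=-60(a+b)^2.\tag{6.6}$$
So $a$, $b$ and $a+b$ are nonzero modulo $p$. The next terms show that $d$ maps to $D(1+3(a+b)^2\epsilon^2)$ modulo $\epsilon^3$. If $\xi$ had order greater than $p$, every element of $\mathbb Z[\zeta_p]$ would map to a constant. This contradicts Lemma 6.2.

*The trace.* With $(n_1,\dots,n_6)=(1,2,2,2,1,1)$, equation (6.5) becomes
$$d=-(u+u^{-1})-\sum_{i=1}^6n_i(u^i-u^{-i})\Big(\frac{s+1}{2(s-1)}+\frac{t+1}{2(t-1)}\Big).$$
For $0<j<p$, the element
$$(s^j-s^{-j})\frac{s+1}{2(s-1)}=\tfrac12s^{-j}+s^{1-j}+\dots+s^{j-1}+\tfrac12s^j$$
has trace $p-2j$. Write $u^i=s^{j_i}=t^{j_i'}$ with $0<j_i,j_i'<p$. Then
$$N=2-2\sum_in_i(p-j_i-j_i')\le2+18(p-2)<18p.\tag{6.7}$$

If $D=1$, equation (6.6) gives $\{s,t\}=\{u^5,u^{-4}\}$. Then $d=u^2-u+1-u^{-1}+u^{-2}$, so $N=p-1$. The summand $\mathfrak s$ contributes $p-3$ to $N$, so the only other summand is $L_{p-2}$. ∎

As a check, for Newton's algebra ($p=29$, $D=16$) formulas (6.6) and (6.7) give $N=42=26+14+2$, as they should.

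### 6.3. The second exponent

**Lemma 6.4.** *If $p>557$ and $m_2\ge8$, then $D=1$.*

*Proof.* Put $w_n=\operatorname{tr}(\operatorname{ad}x)^n$. Let $X_i$ be $\operatorname{ad}x$ acting on the $i$th leg of $\varphi$, and set $\Theta(f)=-(f(X_1,X_2,X_3)\varphi,\varphi)$. The functional $\Theta$ is symmetric, kills multiples of $X_1+X_2+X_3$, and satisfies $\Theta(X_1^n)=w_n$.

Work modulo $X_1+X_2+X_3$. Put $\sigma=-\sum_{i<j}X_iX_j$, $\pi=X_1X_2X_3$ and $p_n=\sum X_i^n$, so that $p_n=\sigma p_{n-2}+\pi p_{n-3}$. Differentiating the traces gives the following identities; the first also uses the Jacobi identity:
$$\frac{(\nabla w_{2i},\nabla w_{2j})}{4ij}=-2\Theta(X_1^{2i-1}X_2^{2j-1})=w_{2i+2j-2}-\tfrac13\Theta(p_{2i-1}p_{2j-1}),$$
$$\frac{\Delta w_{2i}}{2i}=\Theta\Big(\frac{X_1^{2i-1}+X_2^{2i-1}}{X_1+X_2}\Big)=w_{2i-2}+\tfrac13\Theta(\sigma p_{2i-1}/\pi).$$

By Proposition 3.2(1), $w_{2i}=c_iQ^i$ for $i\le4$. For these $i$, the left side of the first identity is $c_iQ^{i-1}w_{2j}$. The relation $25p_3p_7=21p_5^2$ shows that $w_{10}=c_5Q^5$, with
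$$4c_5-25c_2c_4+21c_3^2=0.\tag{6.8}$$
Since $\Delta Q^i=2i(D+2i-2)Q^{i-1}$, the second identity gives
$$(D+2)c_2=\tfrac52,\qquad(D+4)c_3=\tfrac72c_2,$$
$$(D+6)c_4=\tfrac{10}3c_3+\tfrac76c_2^2,\qquad(D+8)c_5=\tfrac{33}{10}c_4+\tfrac{11}5c_2c_3 .$$
Multiplying (6.8) by $(D+2)^3(D+4)^2(D+6)(D+8)$ yields
$$\tfrac{35}{12}(D-1)(D-3)(D-248)=0 .$$

Lemma 6.1 excludes $D=3$. Suppose $D=248$, and define $c_6,c_7$ by $\Delta^iw_{2i}=c_i\Delta^iQ^i$. Applying powers of $\Delta$ to the same identities gives
$$(D+10)c_6=\tfrac{91}{25}c_5+\tfrac{143}{50}c_3^2,\qquad(D+12)c_7=\tfrac{691}{210}c_6+\tfrac{13}6c_2c_5+\tfrac{143}{70}c_3c_4 .$$
The numbers $60^{i-1}c_i$ for $i=2,\dots,7$ are therefore
$$\tfrac35,\quad\tfrac12,\quad\tfrac{313}{635},\quad\tfrac{1089}{2032},\quad\tfrac{135421}{218440},\quad\tfrac{653323}{873760}.$$

The relation $\frac1{15}p_5p_9-\frac1{33}p_3p_{11}=\frac2{49}p_7^2$ requires
$$245c_2c_6-539c_3c_5+330c_4^2-36c_7=0.$$
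But $60^6$ times the left side is
$$-\frac{3^4\cdot7\cdot11\cdot19\cdot37}{2^5\cdot5\cdot43\cdot127^2}\ne0 .$$
Hence $D=1$. ∎

The factor $37$ is a second check: for $p=37$, the standard algebra of type $E_8$ is $L_3\oplus L_{23}$.

### 6.4. Passing to an ordinary Lie algebra

**Lemma 6.5.** *Let $p>7$, and let $\mathfrak h$ be an SLR algebra whose exponents are at most $(p-2)/4$. Then $\mathfrak h$ is standard and comes from a group with the same exponents.*

*Proof.* By (F1), the bracket lifts to a Lie bracket on the corresponding sum $\tilde{\mathfrak h}$ of modules $V_m$. Its Killing form is nondegenerate. Its ideals are $\mathfrak{sl}_2$-stable and so come from ideals of $\mathfrak h$; hence it is simple.

By Seligman's theorem on Lie algebras with nondegenerate Killing form [S, Chapter II], $\tilde{\mathfrak h}$ is the Lie algebra of an adjoint simple group $\mathbf G$. The action gives a map $SL_2\to\mathbf G$.

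The weight-zero space is abelian by the parity rule, because odd transvectants of $X^aY^a$ and $X^bY^b$ vanish. It is therefore a Cartan subalgebra. All roots have even weight, and $\operatorname{ad}e$ maps the Cartan subalgebra isomorphically onto the weight-two space. So all simple roots have weight two and $e$ is regular. Thus the $SL_2$ is principal. ∎

**Proposition 6.6.** *If $p>557$, then $\mathfrak g$ is standard.*

*Proof.* By Lemma 6.4, Proposition 6.3 and Lemma 3.3, we may assume $m_2\le7$. Take the longest initial segment $m_1,\dots,m_n$ of exponents whose consecutive gaps are at most $6$. If $n\ge25$, then
$$N\ge\sum_{i=0}^{24}(p-3-12i)=25p-3675>18p,$$
a contradiction. Hence $m_n\le139\le(p-2)/4$.

Let $\mathfrak g'$ be the sum of the first $n$ summands and $\mathfrak g''$ the sum of the others. By Lemma 6.5 it suffices to show that $\mathfrak g''=0$.

Let $\mathfrak h$ be generated by $\mathfrak s$ and one copy of $L_{2m_2+1}$. By the parity rule, this generator changes exponents by at most $6$. So $\mathfrak g'$ and $\mathfrak g''$ are $\mathfrak h$-modules, and $\mathfrak h\subset\mathfrak g'$. By Lemma 6.5, $\mathfrak h$ lifts to a simple Lie algebra $\tilde{\mathfrak h}$ of rank at least two. It is of exceptional type, because neither $2$ nor $3$ is an exponent.

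The summands of $\Pi\otimes\mathfrak g''$ have odd highest weights $p-2m-2$, with $m\ge m_n+7$. By (F1), this module lifts to an ordinary $\tilde{\mathfrak h}$-module graded by $SL_2$-weights. Suppose it has a simple submodule $V$, and let $w$ be the top degree of $V$.

The $(p-1)$st powers of the negative simple root vectors vanish on $V$ for degree reasons. So $V=L(\lambda)$ for a restricted weight $\lambda$. Symmetry of the grading gives $\langle\lambda,2\rho^\vee\rangle=w$, which is odd. Among the exceptional types this is possible only for $E_7$. In that case $w+17<p$, so $\lambda$ lies in the fundamental alcove and Weyl's character formula applies.

All exponents of $E_7$ are odd. By the parity rule, the dimensions of the $SL_2$-summands of $V$ are therefore even and congruent modulo $4$. Hence
$$(q-q^{-1})\prod_{\alpha>0}\frac{q^{(\lambda+\rho,\alpha)}-q^{-(\lambda+\rho,\alpha)}}{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}}$$
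changes at most by a sign under $q\mapsto iq$. It has a simple zero at $q=1$, and hence a simple zero at $q=i$.

Exactly $28$ positive roots of $E_7$ have even height. So exactly $29$ positive roots must have $(\lambda+\rho,\alpha)$ even. But the roots pairing evenly with a weight of $E_7$ form a system of type $E_7$, $E_6$, $D_6A_1$ or $A_7$. These have $63$, $36$, $31$ and $28$ positive roots respectively. This contradiction shows that $\mathfrak g''=0$. ∎

## 7. Completion of the proofs

*Proof of Theorem A(2) and (3).* Part (2) follows from Theorem 4.1, the opening paragraph of §6, and Proposition 6.6.

For part (3), Theorem 4.1 and Lemma 6.1 give the stated properties of a nonstandard algebra. Each summand contributes at least $2$ to $N$, so Proposition 6.3 bounds its length by $9p$. Thus only finitely many underlying objects occur.

On a fixed object, Lie brackets form a scheme of finite type. By (F5), $H^2_{CE}(\mathfrak g,\mathfrak g)=0$, so the isomorphism class of an SLR bracket is an open orbit. There are only finitely many open orbits. ∎

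*Proof of Corollary D.* Write $\mathcal C$ as in Theorem A(1), with $\mathfrak g=\bigoplus\mathfrak g_i\ne0$.

If $\Gamma=1$, the rank is the product of $(p-m)/(m+1)$ over all exponents of $\mathfrak g$. One factor is $\ell$, and every other factor is at least $(p+3)/(p-1)$. So either $\mathfrak g=\mathfrak s$ and $\mathcal C=\mathrm{Ver}_p^+$, or the rank is at least $\ell+2=(p+3)/2$.

Now suppose $\Gamma\ne1$. All derivations of $\mathfrak g$ are inner and $\mathfrak g$ contains no $\mathbf 1$. So $\Gamma$ acts on $\mathfrak g$ through a finite group of order prime to $p$. By (3.1), the number of its orbits on the simple objects of $\boxtimes_i\mathcal C(\mathfrak g_i)$ is $\dim R^\Gamma$. This is at least $\ell$, because $1,Q,\dots,Q^{\ell-1}$ are nonzero.

Each orbit contributes at least one simple object of $\mathcal C$, and the unit contributes all irreducible representations of $\Gamma$. So the rank is at least $\ell+2$, except possibly when $\Gamma=\mathbb Z/2$. In that case some nontrivial simple object $\mathfrak g_i$ or $\mathfrak g_i\boxtimes\mathfrak g_j$ is fixed. It contributes two simple objects, and the rank is again at least $\ell+2$. ∎
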